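\documentclass[onecolumn,12pt,journal,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bw}{\operatorname{bw}}

\begin{document}
\title{Polynomial Time Approximation of Rank-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rank-width measures how well a graph can be taken apart along cuts whose
adjacency matrices have small rank. The known algorithms that approximate it
within a constant factor take time exponential in the width $k$. To our
knowledge it has been open whether polynomial time suffices to find a
decomposition of width polynomial in $k$. Cuts valued by a rank also govern
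linear deterministic wireless networks, where Ebrahimi and Fragouli showed how to
find a minimum cut efficiently by building linearly independent paths.

In this paper we compute, in deterministic polynomial time, a
decomposition of width $O(k+k^2/\log n)$ for a graph on $n$ vertices; such paths
give one way to find the minimum cuts that this requires. The
algorithm extends to the branch-width of matroids and of connectivity functions.
More generally, it achieves width $O(k^2/s)$ in time $2^s\,\mathrm{poly}(n,k)$
for $1\le s\le k$, and we prove that this tradeoff is optimal for matroids given
by a rank oracle. When ranks are taken over the rationals, we go beyond the
oracle bound and achieve width $O(k\log^3 n)$ in polynomial time.
\end{abstract}

\section{Introduction}

Consider a graph with vertex set $V$ and adjacency matrix $A$, and regard each
vertex as a radio that is heard by all its neighbors. If the vertices of $X$
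transmit and all others listen, the number of independent symbols that cross is
\[
\rho(X)=\rank A[X,V\setminus X].
\]
This can be far below the number of crossing edges. A complete graph has cuts
with about $|V|^2/4$ edges, and none of them has rank above one.

Avestimehr, Diggavi and Tse \cite{ADT} proved that the capacity of a linear
deterministic relay network is the minimum of such ranks over all
source-destination cuts. Ebrahimi and Fragouli \cite{EF}, building on \cite{AF},
made this algorithmic. They replace disjoint paths by \emph{linearly independent}
(LI) paths, which they add one at a time while rewiring the earlier ones. When no
further path can be added, the nodes marked by the search form a minimum cut. A
matroidal treatment appears in \cite{GIZ}.

We study cuts valued by a rank in a problem that has no source and no
destination, where the algorithm of \cite{EF} can serve as a subroutine. The
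\emph{rank-width} of a graph, introduced by Oum and Seymour \cite{OS}, is the
least $k$ such that $V$ can be split recursively, down to single vertices, into
sets with $\rho\le k$ over $\mathbf F_2$. The same construction defines the
branch-width of a matroid, and of any symmetric submodular function.

Computing rank-width is NP-hard \cite{Oum}. Oum and Seymour find a decomposition
of width $3k+1$ in time $2^{O(k)}\mathrm{poly}(n)$. Later work gave exact
algorithms and better ratios, and improved the dependence on $n$
\cite{Oum,HO,FK,KS}. All these algorithms are at least exponential in $k$. For
treewidth, in contrast, polynomial time suffices for width $O(k\sqrt{\log k})$
\cite{FHL}. That result rests on multicommodity flows, and flows along edges do
not see linear dependence.

For rank-width we know of two polynomial time guarantees. One can run the
algorithm of \cite{OS} when $k=O(\log n)$ and otherwise return an arbitrary
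decomposition, which gives width $2^{O(k)}$. One can also apply recursively the
balanced cut algorithm of Svitkina and Fleischer \cite{SF}, which loses a factor
of about $\sqrt n$. Neither guarantee is polynomial in $k$.

We prove three results.
\begin{itemize}
\item Width $O(k+k^2/\log n)$ can be achieved in deterministic polynomial time,
and width $O(k^2/s)$ at the price of a factor $2^s$ in the running time
(Theorem~\ref{th1}).
\item For rank over $\mathbb Q$, width $O(k\log^3 n)$ can be achieved in
deterministic polynomial time (Theorem~\ref{th2}).
\item With a matroid rank oracle, the first tradeoff cannot be improved, even by
randomized algorithms (Theorem~\ref{th3}).
\end{itemize}
The last result does not apply to an explicitly given matrix. We do not determine
the best possible guarantee for rank-width over $\mathbf F_2$.

Several ingredients come from earlier work. The outer loop of our algorithm is
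that of \cite{OS}. Detecting a small cut through the imbalance of random signs is
the idea of \cite{SF}, and our lower bound follows their method of hiding a
structure that almost no query reveals. We place the signs on a basis of the
current cut instead of on all vertices, which removes the polynomial dependence
on $n$, and we derandomize them. The rounding of metrics in Section~\ref{sec4}
follows Leighton and Rao \cite{LR}. The main new step is also in that section. It
turns a set of LI channels into an ordinary weighted graph whose cuts never
exceed the ranks.

Section~\ref{sec2} fixes the notation. Section~\ref{sec3} presents and analyzes
the general algorithm, Section~\ref{sec4} treats rational rank, and
Section~\ref{sec5} proves the lower bound. Section~\ref{sec6} closes with open
questions.

\section{Model and Definitions}\label{sec2}

Throughout, $|V|=n\ge2$, and $k\ge1$ is an integer. We write $\log$ for the
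binary logarithm. For a vector $x$ on $V$ we write $x(Z)=\sum_{v\in Z}x_v$.

\begin{definition}
{\em (Connectivity Function).} A function $f:2^V\to\mathbb Z$ is a connectivity
function if $f(\emptyset)=0$, $f(X)=f(V\setminus X)$ and
$f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y)$ for all $X,Y\subseteq V$.\hfill$\square$
\end{definition}

Such a function is nonnegative and subadditive. Symmetry and submodularity also
give
\begin{equation}\label{posi}
f(X\setminus Y)+f(Y\setminus X)\le f(X)+f(Y).
\end{equation}

\begin{definition}
{\em (Branch-Width).} A decomposition of $f$ is a tree of maximum degree at most
three whose leaves are the elements of $V$. Deleting an edge splits the leaves
into two sets, which are said to be displayed. The width of the decomposition is
the largest value of $f$ on a displayed set, and $\bw(f)$ is the least width of a
decomposition.\hfill$\square$
\end{definition}

A matroid with rank function $r$ has the connectivity function
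\begin{equation}\label{lam}
f(X)=r(X)+r(V\setminus X)-r(V).
\end{equation}
Some authors add one to this value. The cut-rank $\rho$ of a symmetric matrix $A$
is also a connectivity function. For an adjacency matrix, $\bw(\rho)$ is the
rank-width when the field is $\mathbf F_2$, and the $\mathbb Q$-rank-width
\cite{OSV} when the field is $\mathbb Q$.

\begin{definition}\label{deflin}
{\em (Linear Connectivity Function).} Let $M$ be a matrix whose columns are
divided into groups $M_v$, $v\in V$, and let $r(X)$ be the rank of the groups in
$X$. The function (\ref{lam}) is then called linear.\hfill$\square$
\end{definition}

Cut-rank fits this definition. Take $M=[I\,|\,A]$, and give $v$ the columns $e_v$
and $Ae_v$. Then
\begin{equation}\label{IA}
r(X)=|X|+\rho(X),
\end{equation}
so that $f=2\rho$.

\begin{definition}
{\em (LI Channels).} A pair $R,C\subseteq V$ with $|R|=|C|$ is a set of LI
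channels of $A$ if $A[R,C]$ is nonsingular. Its size is $|R|$. The sets $R$ and
$C$ may overlap, and they may be empty.\hfill$\square$
\end{definition}

In a layered linear deterministic network, a family of paths is LI if the inputs
and outputs it uses between any two consecutive layers span a nonsingular
transfer matrix. We use the following result \cite[Theorem 1]{EF}. \emph{Over a
finite field, the maximum number of LI source-destination paths equals the
minimum rank of a cut. A maximum family is found in polynomial time, and the
nodes marked in the final search are the source side of a minimum cut.}

\begin{definition}
{\em (Tokens).} A placement of $t$ tokens is a vector $x\in\mathbb Z_{\ge0}^V$
with $x(V)=t$. A set $Z$ is \emph{balanced} if $t/3\le x(Z)\le2t/3$. It is
\emph{sparse} if $f(Z)<\min\{x(Z),x(V\setminus Z)\}$.\hfill$\square$
\end{definition}

\section{The Decomposition Algorithm}\label{sec3}

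\subsection{Main Idea}

We split $V$ repeatedly and keep the value of every part below a threshold. When
a part reaches the threshold, we put $t$ tokens outside it to represent the
symbols that cross its boundary. Any sparse set then splits the part into two
pieces of smaller value.

If $\bw(f)\le k$, some balanced set $Z$ has $f(Z)\le k$. The algorithm of
\cite{OS} guesses which tokens lie in $Z$, and this guess is the exponential
step. We instead declare half of the tokens to be transmitters and half to be
receivers, and try to connect them by LI paths. Typically the transmitters in $Z$
differ in number from the receivers in $Z$ by about $\sqrt t$. When this exceeds
$k$, the paths do not exist. The marked nodes need not be $Z$, but they form a
sparse set, and that is enough.

\subsection{Algorithm Description}

A \emph{test} takes an integer vector $\sigma$ on $V$ and returns a set $Z$ that
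minimizes $f(Z)-\sigma(Z)$. A \emph{search routine} takes a placement of $t$
tokens and either returns a sparse set or fails. We call it \emph{sound} if it
fails only when no balanced set has $f(Z)\le k$.

The outer loop has parameters $k$ and $t\ge2k$.
\begin{enumerate}
\item If $f(\{v\})>k$ for some $v$, report that $\bw(f)>k$.
\item Start from the single part $V$. While some part $X$ has at least two
elements, replace it by two parts as follows.
\begin{enumerate}
\item If $f(X)<t$, use $\{v\}$ and $X\setminus\{v\}$ for any $v\in X$.
\item If $f(X)\ge t$, place $t$ tokens on $V\setminus X$ so that
\begin{equation}\label{feas}
x(Y)\le f(Y)\quad\text{for all }Y\subseteq V\setminus X,
\end{equation}
and call the search routine. If it returns $Z$, use $X\cap Z$ and $X\setminus Z$.
If it fails, report that $\bw(f)>k$.
\end{enumerate}
\item Return the binary tree that records the splits.
\end{enumerate}

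We now describe the search routine of this section, which has a parameter $s$
with $1\le s\le k$. Let $m$ be the least power of two with $m\ge16k^2/s^2$, and
let $t=2sm$. Then
\begin{equation}\label{tsize}
32k\le 32k^2/s\le t<64k^2/s .
\end{equation}
Partition the pairs of tokens into $t-1$ perfect matchings, as in a round-robin
tournament. Index the $sm$ pairs of each matching by $(i,j)$, with
$i\in\{1,\dots,s\}$ and $j\in\mathbf F_m$, and order the two tokens of each pair.
Let $\mathcal E$ be the list of the $m^4$ vectors
\[
\varepsilon_j=(-1)^{\operatorname{Tr}(c_0+c_1j+c_2j^2+c_3j^3)},
\qquad c_0,\dots,c_3\in\mathbf F_m ,
\]
where $\operatorname{Tr}$ is the trace to $\mathbf F_2$. The coordinates of a
uniform member of $\mathcal E$ are uniform signs, and any four are independent.

For every matching, every $\varepsilon\in\mathcal E$ and every
$b\in\{\pm1\}^s$, the routine does the following.
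\begin{enumerate}
\item It gives the first token of pair $(i,j)$ the sign $b_i\varepsilon_j$, and
the second token the opposite sign.
\item It runs the test, with $\sigma_v$ equal to the sum of the signs at $v$.
\item If the resulting set has $f(Z)<\sigma(Z)$, it returns $Z$.
\end{enumerate}
If no choice returns a set, the routine fails.

\subsection{Propositions Used in the Algorithm}

\begin{proposition}\label{ptest}
If $f$ is linear over a finite field, a test is one unicast computation in a
linear deterministic network with three layers.
\end{proposition}
\begin{IEEEproof}
The layers are a source, one relay for each $v\in V$, and a destination. The
source transmits a vector $y$, and relay $v$ hears $M_v^{\mathsf T}y$. Relay $v$
transmits $y_v$, and the destination hears $\sum_vM_vy_v$. In addition, there are
$\sigma_v^+=\max(\sigma_v,0)$ private channels from the source to $v$, and
$\sigma_v^-=\max(-\sigma_v,0)$ private channels from $v$ to the destination.

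Consider the cut that puts the relays of $Z$ on the source side. Its transfer
matrix is block diagonal, with rank
\[
r(V\setminus Z)+\sigma^+(V\setminus Z)+r(Z)+\sigma^-(Z)
=f(Z)-\sigma(Z)+r(V)+\sigma^+(V).
\]
The last two terms do not depend on $Z$. Hence the relays marked by the algorithm
of \cite{EF} minimize $f(Z)-\sigma(Z)$.
\end{IEEEproof}

For cut-rank we apply this to $2\rho$ and $2\sigma$. For any other connectivity
function, a test is the minimization of a submodular function, which takes
polynomial time \cite{GLS}.

\begin{proposition}\label{ptok}
If $f(X)\ge t$, a placement of $t$ tokens that satisfies (\ref{feas}) can be
found with at most $n+t$ tests.
\end{proposition}
\begin{IEEEproof}
Visit the elements of $V\setminus X$ in turn, and add tokens to each for as long
as (\ref{feas}) remains true. Stop when $t$ tokens are placed. One test checks
(\ref{feas}): take $\sigma=x$ outside $X$ and $\sigma=-t$ on $X$, so that every
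set meeting $X$ has $\sigma\le0$.

Suppose that fewer than $t$ tokens get placed. Then every element outside $X$
lies in a tight set, that is, a set $Y\subseteq V\setminus X$ with $x(Y)=f(Y)$.
If $Y$ and $Y'$ are tight, then
\[
x(Y\cup Y')\ge f(Y)+f(Y')-f(Y\cap Y')\ge f(Y\cup Y'),
\]
so their union is tight. Thus $x(V\setminus X)=f(X)\ge t$, a contradiction.
\end{IEEEproof}

\begin{proposition}\label{psplit}
If the tokens lie outside $X$ and satisfy (\ref{feas}), and $Z$ is sparse, then
$X\cap Z$ and $X\setminus Z$ are nonempty and have value less than $f(X)$.
\end{proposition}
\begin{IEEEproof}
Let $Y=V\setminus X$. We have $f(Y\setminus Z)\ge x(V\setminus Z)>f(Z)$.
Therefore (\ref{posi}) gives
\[
f(X\cap Z)=f(Z\setminus Y)\le f(Z)+f(Y)-f(Y\setminus Z)<f(X).
\]
The complement of $Z$ is sparse too, so $f(X\setminus Z)<f(X)$. Neither piece
equals $X$, and so neither is empty.
\end{IEEEproof}

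\begin{proposition}\label{pbal}
If no element holds more than $2t/3$ tokens, every decomposition displays a
balanced set.
\end{proposition}
\begin{IEEEproof}
Otherwise, direct each edge towards the side with more than $2t/3$ tokens. Some
node has no outgoing edge. It is not a leaf, by hypothesis. It therefore has at
most three branches, each with fewer than $t/3$ tokens, which is impossible.
\end{IEEEproof}

\subsection{An Example}

\begin{example}{\em Finding a cut from an imbalance.}
Let $V=V_1\cup V_2$ be the direct sum of two uniform matroids of rank two on four
elements, with one token on each element. Here $r(V)=4$, and we use four positive
signs. The signs pass the test exactly when the network of
Proposition~\ref{ptest} has eight LI paths.

With the signs $++--$ on both halves, there are eight paths, and we learn
nothing. With $+++-$ on $V_1$ and $+---$ on $V_2$, the minimum of $f-\sigma$ is
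$-2$, and there are only six paths. The minimum is attained by $V_1$, and also by
the three positive elements of $V_1$. Both sets are sparse, although the signs
did not identify the two halves.\hfill$\square$
\end{example}

\subsection{Main Result}

\begin{theorem}\label{th1}
Let $f$ be a connectivity function and $1\le s\le k$. In deterministic time
$2^s\,\mathrm{poly}(n,k)$, with evaluations of $f$ at unit cost, the algorithm
either returns a decomposition of width less than $65k^2/s$ or correctly reports
that $\bw(f)>k$.
\end{theorem}
\begin{IEEEproof}
By Lemma~\ref{lsign} below, the search routine is sound. By Lemma~\ref{louter},
the algorithm either reports correctly or returns a decomposition of width less
than $t+k$. By (\ref{tsize}), $t+k<65k^2/s$. The running time is bounded in
Proposition~\ref{ptime}.
\end{IEEEproof}

\begin{lemma}\label{louter}
With $t\ge2k$ and any sound search routine, the outer loop either returns a
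decomposition of width less than $t+k$ or correctly reports that $\bw(f)>k$.
\end{lemma}
\begin{IEEEproof}
Every decomposition displays all singletons, so a report in Step 1 is correct.
Step 2(a) creates parts of value at most $k$ and at most $t-1+k$. Step 2(b)
decreases values, by Proposition~\ref{psplit}. Hence all parts have value less
than $t+k$. The displayed sets are these parts and their complements.

Suppose that $\bw(f)\le k$. In Step 2(b), (\ref{feas}) gives
$x_v\le f(\{v\})\le k\le t/2$. By Proposition~\ref{pbal}, an optimal
decomposition displays a balanced set of value at most $k$. A sound routine
therefore does not fail.
\end{IEEEproof}

\begin{lemma}\label{lsign}
The search routine returns only sparse sets, and it is sound.
\end{lemma}
\begin{IEEEproof}
The signs sum to zero, so $\sigma(Z)=-\sigma(V\setminus Z)$. It follows that
$\sigma(Z)\le\min\{x(Z),x(V\setminus Z)\}$, and every returned set is sparse.

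Let $Z$ be balanced with $f(Z)\le k$. It suffices to find a choice of signs with
$\sigma(Z)>k$. At least $2t^2/9$ pairs of tokens are separated by $Z$, so one of
the matchings contains at least $2t/9$ separated pairs. Fix it. Let $y_{ij}$ be
$1$ if only the first token of pair $(i,j)$ is in $Z$, let it be $-1$ if only the
second is, and let it be $0$ otherwise. Put
\[
n_i=\sum_jy_{ij}^2\le m,\qquad \xi_i=\sum_j\varepsilon_jy_{ij},
\]
so that $\sum_in_i\ge2t/9$ and $\sigma(Z)=\sum_ib_i\xi_i$.

For $\varepsilon$ uniform in $\mathcal E$, four-wise independence gives
$\mathbb E\xi_i^2=n_i$ and $\mathbb E\xi_i^4\le3n_i^2$. H\"older's inequality
gives $(\mathbb E\xi_i^2)^3\le(\mathbb E|\xi_i|)^2\,\mathbb E\xi_i^4$. Thus
$\mathbb E|\xi_i|\ge\sqrt{n_i/3}\ge n_i/\sqrt{3m}$. Some $\varepsilon$ therefore
satisfies
\[
\sum_i|\xi_i|\ge\frac{2t}{9\sqrt{3m}}=\frac{4s\sqrt m}{9\sqrt3}
\ge\frac{16k}{9\sqrt3}>k .
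\]
Choosing $b_i$ to be the sign of $\xi_i$ completes the proof.
\end{IEEEproof}

\subsection{Algorithm Complexity}

\begin{proposition}\label{ptime}
The algorithm performs at most $n(n+t+tm^42^s)$ tests, all with
$|\sigma_v|\le t$.
\end{proposition}
\begin{IEEEproof}
There are at most $n-1$ splits. Each uses at most $n+t$ tests to place tokens and
at most $tm^42^s$ tests in the search. Both $t$ and $m$ are $O(k^2)$.
\end{IEEEproof}

\begin{corollary}\label{cor1}
For a graph of rank-width at most $k$, or a matroid of branch-width at most $k$
given by a rank oracle, a decomposition of width $O(k+k^2/\log n)$ can be found
in deterministic time $\mathrm{poly}(n)$.
\end{corollary}
\begin{IEEEproof}
Run the algorithm for $k'=1,2,\dots$, with $s=\min(k',\lceil\log n\rceil)$, until
it returns a decomposition. This happens for some $k'\le\min(k,n)$.
\end{IEEEproof}

The same holds for linear orders, up to a logarithm. The width of an order of $V$
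is the largest value of $f$ on a prefix. Its minimum is the linear rank-width of
a graph, or the path-width of a matroid. For the matroid of a linear code it is
the trellis state complexity, which is NP-hard to compute \cite{Kas}.

\begin{corollary}
If a graph or matroid has an order of width at most $k$, an order of width
$O(k^2+k\log n)$ can be found in deterministic polynomial time.
\end{corollary}
\begin{IEEEproof}
Singletons have value at most one, so a caterpillar tree shows that $\bw(f)\le k$.
Traverse the rooted tree given by Corollary~\ref{cor1}, always entering the larger
child first. A prefix is the union of the current leaf and of the completed
siblings of its ancestors. There are at most $\log n$ such siblings, since each
marks a step into a smaller child. Now apply subadditivity.
\end{IEEEproof}

\section{Rank over the Rationals}\label{sec4}

In this section $A$ is a symmetric integer matrix with entries of absolute value
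at most $B\ge1$, and $f=\rho$ is its cut-rank over $\mathbb Q$. We put
\[
L=\lceil\log n\rceil+1,\qquad \Lambda=\lceil\log(2nB)\rceil,\qquad a=2nB .
\]

\subsection{Main Idea}

We keep the outer loop and replace the search routine. Suppose that the vertices
are arranged on a line, and that the cuts along the line have large rank. Then a
single set of LI channels realizes all these ranks at once. Its determinant is a
nonzero integer, and so it cannot be small.

We now read $A$ as a matrix of real channel gains. We amplify the channels that
point along the line and attenuate those that point against it. The LI channels
force many singular values to rise above the level $a$. The rate at which they
rise is the total edge length of a certain weighted graph $H$, and every cut of
$H$ weighs at most the rank of that cut. Graphs of this kind replace the flows
that are used for treewidth.

\subsection{Algorithm Description}

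For heights $h\in\{0,\dots,n\}^V$ and a gain $z\ge1$, define
\begin{equation}\label{defK}
T_{uv}=A_{uv}z^{h_v-h_u},\qquad
K=aT(a^2I+T^{\mathsf T}T)^{-1},\qquad H_{uv}=K_{uv}^2 .
\end{equation}
Let $\mathcal Z=\{(1+n^{-3})^g:\ g=0,1,\dots,3n^4\Lambda\}$. Let $\mathcal H$ be
the set of all matrices $H$ obtained with $z\in\mathcal Z$. Each of them is
rational, and is computed from $h$ and $z$ in time polynomial in $n$ and
$\log B$.

Set $t=864L^2\Lambda(k+3)$. Since $\rho\le n/2$, the search is called only if
$t\le n$. Given the tokens $x$, let $\mathcal P$ be the polytope of semimetrics
$d:V\times V\to[0,1]$ that satisfy
\begin{align}
\sum_{u,v}x_ux_v\,d(u,v)&\ge 4t^2/9,\label{spread}\\
\sum_{u,v}H_{uv}\,d(u,v)&\le k\qquad\text{for all }H\in\mathcal H.\label{cost}
\end{align}
Both sums are over ordered pairs. The search routine runs the ellipsoid method to
decide whether $\mathcal P$ is empty. It handles each proposed point $d$ as
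follows.
\begin{enumerate}
\item If $d$ is not a semimetric with values in $[0,1]$, or violates
(\ref{spread}), it supplies a violated constraint.
\item Otherwise it computes the function $\phi$ of Lemma~\ref{lline}. If some
level set $\{\phi>\theta\}$ is sparse, it stops and returns that set.
\item Otherwise it sets $h_v=\lfloor n\phi_v\rfloor$, tries all
$z\in\mathcal Z$, and supplies a violated constraint (\ref{cost}).
\end{enumerate}
If the ellipsoid method declares $\mathcal P$ empty, the routine fails.

\subsection{Main Result}

\begin{theorem}\label{th2}
In deterministic time polynomial in $n$ and $\log B$, the algorithm either
returns a decomposition of $\rho$ of width $O(k\log^2n\,\log(2nB))$ or correctly
reports that $\bw(\rho)>k$.
\end{theorem}
\begin{IEEEproof}
For $\phi:V\to[0,1]$ write $\hat\rho(\phi)=\int_0^1\rho(\{\phi>\theta\})\,d\theta$.

We first show that Step 3 always finds a violated constraint. No level set is
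sparse there, so Lemma~\ref{lline} gives
$\hat\rho(\phi)\ge t/(72L)=12L\Lambda(k+3)$. By Lemma~\ref{lgain}, some
$z\in\mathcal Z$ gives
\[
\sum_{u,v}H_{uv}\,d(u,v)\ge\sum_{u,v}H_{uv}|\phi_u-\phi_v|\ge k+1 .
\]

Thus, until a sparse set is found, the three steps are a separation oracle for
$\mathcal P$ that never accepts a point. All constraints of $\mathcal P$ have
polynomial encoding length. For such a polytope, the ellipsoid method decides
emptiness with polynomially many calls to a separation oracle \cite[Ch.~6]{GLS}.
So in polynomial time we either find a sparse set or learn that $\mathcal P$ is
empty.

Suppose that $Z$ is balanced and $\rho(Z)\le k$. Let $d(u,v)$ be one if $Z$
separates $u$ from $v$, and zero otherwise. This semimetric satisfies
(\ref{spread}), and it satisfies (\ref{cost}) by Lemma~\ref{lvalid}. Hence
$\mathcal P$ is nonempty, and the routine is sound. Lemma~\ref{louter} now bounds
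the width by $t+k$.
\end{IEEEproof}

The next two proofs use the block matrices
\[
\Omega=\begin{pmatrix}0&T\\-T^{\mathsf T}&0\end{pmatrix},\qquad N=aI+\Omega .
\]
The upper right block of $aN^{-1}$ is $-K$. Since $\Omega$ is skew-symmetric,
both $aN^{-1}$ and $\Omega N^{-1}=N^{-1}\Omega$ have operator norm at most one.
If $\mu_1\ge\dots\ge\mu_n$ are the singular values of $T$, those of $K$ are
$a\mu_i/(a^2+\mu_i^2)$. Therefore
\begin{equation}\label{Knorm}
\|K\|\le1/2,\qquad \sum_{u,v}H_{uv}=\|K\|_F^2\le n/4 .
\end{equation}

\begin{lemma}\label{lvalid}
For every $H$ as in (\ref{defK}) and every $Z\subseteq V$, the sum of $H_{uv}$
over the ordered pairs separated by $Z$ is at most $\rho(Z)$.
\end{lemma}
\begin{IEEEproof}
Let $P$ be the diagonal projection onto the coordinates in $Z$. The sum in
question is $\|PK-KP\|_F^2$.

The matrix $E=PT-TP$ consists, up to sign, of the two off-diagonal blocks of $T$.
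Scaling rows and columns does not change their ranks, so $\rank E=2\rho(Z)$. With
$\tilde P=\operatorname{diag}(P,P)$ we have
\[
\tilde PN-N\tilde P=\begin{pmatrix}0&E\\E^{\mathsf T}&0\end{pmatrix},\qquad
\tilde PN^{-1}-N^{-1}\tilde P=-N^{-1}(\tilde PN-N\tilde P)N^{-1}.
\]
The second matrix thus has rank $4\rho(Z)$. Its upper right block is a multiple
of $PK-KP$, so $\rank(PK-KP)\le4\rho(Z)$.

Finally, $PK-KP$ consists, up to sign, of the two off-diagonal blocks of $K$. Its
operator norm is at most $1/2$ by (\ref{Knorm}). Hence
$\|PK-KP\|_F^2\le4\rho(Z)/4$.
\end{IEEEproof}

\begin{lemma}\label{lgain}
Let $\phi:V\to[0,1]$ and $h_v=\lfloor n\phi_v\rfloor$. For some
$z\in\mathcal Z$,
\[
\sum_{u,v}H_{uv}|\phi_u-\phi_v|\ge\frac{\hat\rho(\phi)}{12L\Lambda}-2 .
\]
\end{lemma}
\begin{IEEEproof}
{\em Step 1: One set of LI channels realizes all level cuts.}
Give weight $\phi_v$ to both columns $e_v$ and $Ae_v$ of $[I\,|\,A]$. The columns
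$\{e_u:u\notin R\}\cup\{Ae_v:v\in C\}$ form a basis exactly when $(R,C)$ is a set
of LI channels. This basis has weight $\phi(V)+\phi(C)-\phi(R)$. The greedy
algorithm shows that the largest weight of a basis is
$\int_0^1r(\{\phi>\theta\})\,d\theta$, which is $\phi(V)+\hat\rho(\phi)$ by
(\ref{IA}). So some set of LI channels has $\phi(C)-\phi(R)=\hat\rho(\phi)$.

Let $W_j$ be the maximum of $h(C)-h(R)$ over sets of LI channels of size at most
$j$, and let $J=W_n$. Then $W_0=0$, and rounding the heights gives
\begin{equation}\label{Jbound}
J\ge n\hat\rho(\phi)-n .
\end{equation}
If $J=0$, then $\hat\rho(\phi)\le1$ and the lemma is trivial. Assume that $J\ge1$.

{\em Step 2: Many singular values become large.}
The sequence $0,1,2,4,\dots,2^{L-1}$ has $L$ gaps and ends at a value that is at
least $n$. Hence two consecutive terms $j<j'$ satisfy
$\Delta=W_{j'}-W_j\ge J/L$. Put $p=j'-j$. Then $j\le p\le j+1$ and $p\le n$, and
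$\Delta$ is a positive integer. The channels that attain $W_{j'}$ have a size
$\ell$ with $j<\ell\le j'$.

The minor of $T$ on $(R,C)$ equals $\det A[R,C]\cdot z^{h(C)-h(R)}$. The product
$\mu_1\cdots\mu_i$ is the operator norm of the matrix of all $i\times i$ minors.
It is at least the absolute value of each entry of that matrix, and at most its
Frobenius norm. A nonzero minor of $A$ of order $i$ has absolute value between
$1$ and $i!B^i$. For $z\ge1$ we conclude that
\[
\mu_1\cdots\mu_\ell\ge z^{W_{j'}},\qquad
\mu_1\cdots\mu_j\le\binom nj\,j!B^jz^{W_j}\le(nB)^jz^{W_j}.
\]
Dividing gives $\mu_{j+1}^{\ell-j}\ge z^\Delta/(nB)^j$. Write $z=e^\tau$, and let
\begin{equation}\label{taustar}
\tau^*=\frac p\Delta\ln(nBa)\le\frac{3p\Lambda}{2\Delta}\le\frac{3n\Lambda}2 .
\end{equation}
At $\tau=\tau^*$ we obtain $\mu_{j+1}^{\ell-j}\ge a^p$. Since $\ell-j\le p$, this
gives $\mu_{j+1}\ge a$.

{\em Step 3: Their rate of growth is the length of $H$.}
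Let $Q=a^2I+T^{\mathsf T}T$, and define
\[
\gamma(\tau)=\sum_i\frac{\mu_i^2}{a^2+\mu_i^2}=n-a^2\tr Q^{-1}.
\]
We have $\gamma(0)\le\|A\|_F^2/a^2\le1/4$. By Step 2,
$\gamma(\tau^*)\ge(j+1)/2\ge p/2$.

With $\Phi=\operatorname{diag}(h)$, the derivative of $T$ in $\tau$ is
$T'=T\Phi-\Phi T$. Therefore
\begin{align*}
\gamma'(\tau)&=2a^2\tr(Q^{-2}T^{\mathsf T}T')
=2\tr(K^{\mathsf T}K\Phi)-2\tr(KK^{\mathsf T}\Phi)=2\Gamma(\tau),\\
\text{where}\quad\Gamma(\tau)&=\sum_{u,v}H_{uv}(h_v-h_u).
\end{align*}
By the mean value theorem and (\ref{taustar}), some $\tau\in[0,\tau^*]$ has
\[
\Gamma(\tau)\ge\frac{p/4}{2\tau^*}\ge\frac{\Delta}{12\Lambda}
\ge\frac J{12L\Lambda}.
\]

{\em Step 4: Restricting the gain to $\mathcal Z$.}
Let $\Psi=\operatorname{diag}(-\Phi,\Phi)$. Then $\Omega'=\Psi\Omega+\Omega\Psi$,
and so
\[
(aN^{-1})'=-(aN^{-1})\Psi(\Omega N^{-1})-(N^{-1}\Omega)\Psi(aN^{-1}).
\]
Thus $\|K'\|\le2n$. Together with (\ref{Knorm}), this gives
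$|\Gamma'|\le2n\|K\|_F\|K'\|_F\le2n^3$. The natural logarithms of the members of
$\mathcal Z$ cover $[0,3n\Lambda/2]$ with gaps of at most $n^{-3}$. Some
$z\in\mathcal Z$ therefore has $\Gamma\ge J/(12L\Lambda)-2$.

For this $z$, use $|h_u-h_v|\le n|\phi_u-\phi_v|+1$, (\ref{Knorm}) and
(\ref{Jbound}) to get
\[
\sum_{u,v}H_{uv}|\phi_u-\phi_v|\ge\frac\Gamma n-\frac14
\ge\frac{\hat\rho(\phi)-1}{12L\Lambda}-\frac2n-\frac14
\ge\frac{\hat\rho(\phi)}{12L\Lambda}-2 .
\]
\end{IEEEproof}

\begin{lemma}\label{lline}
Let $t\le n$, and let $d$ be a semimetric with values in $[0,1]$ that satisfies
(\ref{spread}). In polynomial time we can find $\phi:V\to[0,1]$ with
$|\phi_u-\phi_v|\le d(u,v)$ and
\[
\int_0^1\min\{x(\{\phi>\theta\}),\,x(\{\phi\le\theta\})\}\,d\theta
\ge\frac t{72L}.
\]
\end{lemma}
\begin{IEEEproof}
Let $\eta=1/(9L)$. While tokens remain, choose a vertex $u$ that holds one, and
let $b_i$ count the remaining tokens within distance $i\eta$ of $u$. Take the
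least $i\ge0$ with $b_{i+1}\le2b_i$. Then $i\le\log t\le L$. The $b_i$ inner
tokens form a cluster with center $u$, and all $b_{i+1}$ tokens are removed.

At least $t/2$ tokens end up in clusters. Every cluster lies within distance
$1/9$ of its center, and different clusters are more than $\eta$ apart. We
distinguish two cases.
\begin{enumerate}
\item Every cluster has fewer than $t/8$ tokens. Divide the clusters into two
groups with at least $t/8$ tokens each, and let $\phi$ be the distance from the
first group. The integrand is at least $t/8$ for $0\le\theta<\eta$, which gives
the bound.
\item Some cluster, with center $u$, has at least $t/8$ tokens. Let
$\phi=d(u,\cdot)$. By the triangle inequality, the left side of (\ref{spread}) is
at most $2t\sum_vx_v\phi_v$. Hence $\sum_vx_v\phi_v\ge2t/9$, and
$\int_{1/9}^1x(\{\phi>\theta\})\,d\theta\ge t/9$. For $\theta\ge1/9$ we have
$x(\{\phi\le\theta\})\ge t/8$, so the integrand in the lemma is at least
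$x(\{\phi>\theta\})/8$. The integral is thus at least $t/72$.
\end{enumerate}
\end{IEEEproof}

\begin{corollary}
The $\mathbb Q$-rank-width of a graph can be approximated within a factor
$O(\log^3n)$ in deterministic polynomial time. In the same time, a graph of
clique-width $k$ can be given a decomposition of width $O(k\log^3n)$ over
$\mathbf F_2$.
\end{corollary}
\begin{IEEEproof}
Apply Theorem~\ref{th2} with $B=1$ and increasing values of $k$. For the second
claim, $\mathbb Q$-rank-width is at most clique-width \cite{OSV}, and the rank of
a zero-one matrix over $\mathbf F_2$ is at most its rank over $\mathbb Q$.
\end{IEEEproof}

\section{A Matching Lower Bound}\label{sec5}

We return to algorithms that see only the values of a rank function.

\begin{theorem}\label{th3}
Let $w\ge k$ and $n\ge4w$ be integers. Suppose that a randomized algorithm with a
rank oracle distinguishes, with probability at least $2/3$, matroids on $n$
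elements of branch-width at most $k$ from those of branch-width greater than $w$.
Then it makes at least $\frac16e^{k^2/(4w)}$ queries in the worst case.
\end{theorem}
\begin{IEEEproof}
We construct matroids on $4w$ elements and make all other elements loops, which
affect neither ranks nor branch-width. Let $\mathcal U$ be the uniform matroid of
rank $2w$. Its connectivity function is $\min(|X|,4w-|X|)$. By
Proposition~\ref{pbal}, with one token on each element, its branch-width is at
least $4w/3>w$.

Order the elements by a permutation $\pi$, and let $X_i$ be the prefix of length
$i$. A set $Y$ of size $2w$ defines a walk with heights $2|Y\cap X_i|-i$, which
starts and ends at zero. The sets whose walks stay in $[-k,k]$ are the bases of a
matroid $\mathcal M_\pi$. This is because the lattice paths between two fixed
paths with common endpoints are the bases of a transversal matroid \cite{BMN}.
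The connectivity of $X_i$ is
\[
\max_Y|Y\cap X_i|-\min_Y|Y\cap X_i|\le k ,
\]
where $Y$ ranges over the bases. Thus $\mathcal M_\pi$ has path-width and
branch-width at most $k$.

Choose $\pi$ uniformly, and fix a query $X$. Fix also a set $Y$ of size $2w$ that
contains $X$ or is contained in it. If $Y$ is a basis of $\mathcal M_\pi$, then
$X$ has the same rank in $\mathcal M_\pi$ and in $\mathcal U$. Put
$j=k+1\le2w$. By the reflection principle, the probability that $Y$ is not a
basis is at most
\[
2\binom{4w}{2w+j}\Big/\binom{4w}{2w}
=2\prod_{i=1}^j\Big(1-\frac j{2w+i}\Big)\le2e^{-k^2/(4w)} .
\]

Fix the random bits of an algorithm that makes at most $q$ queries, and run it on
$\mathcal U$. Its run on $\mathcal M_\pi$ is identical, except with probability
at most $2qe^{-k^2/(4w)}$ over $\pi$. To separate the two cases, this probability
must be at least $1/3$.
\end{IEEEproof}

Theorem~\ref{th1} achieves any width $w\ge65k$ with
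$2^{O(k^2/w)}\mathrm{poly}(n,k)$ queries, so the exponent is optimal up to a
constant factor. With polynomially many queries, the best possible guarantee for
matroids is $\Theta(\min\{n,\,k+k^2/\log n\})$ for $k\le n$. Also, every constant
factor approximation needs $2^{\Omega(k)}$ queries, which matches the dependence
on $k$ in \cite{OS}.

\section{Conclusions}\label{sec6}

We have given polynomial time algorithms that approximate rank-width and matroid
branch-width within a polynomial of the optimum. The general algorithm finds its
cuts by submodular minimization, which LI paths can carry out for linear
functions over a finite field, and it is optimal among algorithms
that use only ranks. Over the rationals, the determinant of a set of LI channels
carries more information than its rank, and this leads to a polylogarithmic
ratio. That argument needs singular values, and we see no counterpart of it over
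a finite field. It remains open whether rank-width over $\mathbf F_2$ admits a
polynomial time guarantee of $k^{2-\epsilon}$ for some $\epsilon>0$.

\end{document}
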